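\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{algo}[theorem]{Algorithm}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\err}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Clip}{\operatorname{Clip}}
\newcommand{\hM}{\widehat M}
\newcommand{\hSig}{\widehat\Sigma}
\newcommand{\boxedtext}[1]{\begin{center}\fbox{\parbox{0.93\textwidth}{#1}}\end{center}}

\title{Learning the Kalman filter under long memory:\\ Optimal error scaling without a stability margin}
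\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how to predict an unknown, partially observed Gaussian linear system from a single trajectory. Efficient algorithms with polylogarithmic regret against the Kalman filter are known when the filter forgets the past quickly or has only real poles. We remove both restrictions. For every marginally stable system with nondegenerate noise, our polynomial-time algorithm has excess prediction error $\widetilde{\cO}(t^{-1})$ at time $t$, and hence polylogarithmic regret. The bound is polynomial in the state and output dimensions, polylogarithmic in the size of the system parameters, and free of any stability, observability or controllability margin. The scaling in $t$ is optimal up to logarithms. In the proof, errors inside the signal subspace are absorbed by a non-unitary change of coordinates, and, as in the analysis of ESPRIT by Ding, Epperly, Lin and Zhang, a one-step shift sees only a small fraction of the remaining error. The main new tool is a perturbation bound for eigenvalue clipping in the cone of positive definite matrices.
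\end{abstract}

\tableofcontents

\section{Introduction}

Predicting the next output of a noisy linear system is a basic task in signal processing, control and time series analysis. If the system is known, the Kalman filter \cite{Kal60} is the optimal predictor. This paper concerns an unknown system
\begin{equation}\label{eq:model}
x_{t+1}=Ax_t+Bw_t,\qquad y_t=Cx_t+Dw_t,\qquad t=1,2,\dots
\end{equation}
The \emph{state} $x_t\in\R^r$ is hidden, and only the \emph{output} $y_t\in\R^p$ is observed. We fix a horizon $T\ge2$ and a number $\kappa\ge1$, and make three assumptions.

\begin{enumerate}[label=\Alph*.]
\item \textbf{Gaussian noise.} The $w_t$ are independent $\cN(0,I_{r+p})$ vectors. This allows any joint covariance of process and measurement noise. The initial state $x_1$ is deterministic and unknown.
\item \textbf{No explosion.} We have $\|A^j\|\le\kappa$ for $0\le j\le 2T$, and $\|B\|,\|C\|,\|D\|,\|x_1\|\le\kappa$.
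\item \textbf{Nondegenerate outputs.} The covariance matrix of $(y_1,\dots,y_T)$ is at least $\kappa^{-1}I$. For example, this holds if the measurement noise is independent of the process noise and has covariance at least $\kappa^{-1}I$.
\end{enumerate}

Our bounds involve $\kappa$ only through a number
\[
\Lambda\ \ge\ \log\bigl(2\kappa T(r+p)\bigr),
\]
which is given to the algorithm together with $r$. If $A$ is \emph{marginally stable}, meaning that its spectral radius is at most one, its Schur form gives
\begin{equation}\label{eq:schur}
\|A^j\|\le\bigl(1+j(1+\|A\|)\bigr)^{r-1}.
\end{equation}
So unit roots and Jordan blocks are allowed, at the cost of at most a factor $r$ in $\Lambda$.

The Kalman filter knows $A,B,C,D,x_1$ and computes the law $\cN(m_t,S_t)$ of $y_t$ given $y_1,\dots,y_{t-1}$. The \emph{excess error} of a forecast $\widehat P_t$ is
\[
\err_t:=\KL\bigl(\cN(m_t,S_t)\,\big\|\,\widehat P_t\bigr).
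\]
Thus $\sum_t\E\err_t$ is the expected regret against the Kalman filter in logarithmic loss. We also treat square loss.

\boxedtext{\textbf{Prediction problem:} Under assumptions A--C, compute from $y_1,\dots,y_{t-1}$ a forecast $\widehat P_t$ with $\E\err_t$ as small as possible.}

The model has finitely many parameters, so one expects error of order $1/t$ and regret of order $\log T$ \cite{Ris84}. The generic way to obtain such regret is to mix over a grid of systems, which takes time exponential in the number of parameters. Efficient methods instead regress $y_t$ on the last $L$ outputs \cite{KMTM19,TP23,GLS20,QZ25}. They need $L$ to exceed the memory of the Kalman filter. This memory is about $1/(1-\rho)$, where $\rho$ is the largest modulus of a pole of the filter, and the guarantees degrade polynomially with it.

The memory can be infinite even when $r=p=1$. For $y_t=w_t-w_{t-1}$ with scalar noise and $w_0=0$, the best predictor from the last $L<t-1$ outputs has excess squared error $1/(L+1)$. Long memory also arises whenever a slowly drifting oscillation is observed in noise. Rashidinejad, Jiao and Russell \cite{RJR20} overcame long memory for filters with real poles by using a small fixed dictionary of filters. They also showed that no small dictionary covers complex poles. The general case remained.

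\boxedtext{\textbf{Question:} Is there a polynomial-time algorithm with regret $\operatorname{poly}(r,p,\Lambda)$ for every system satisfying A--C, wherever the poles of its Kalman filter lie?}

We answer this question affirmatively.

\paragraph{Notation.}
The constants in $\cO(\cdot)$ and $\Omega(\cdot)$ are absolute, and $\widetilde\cO$ hides powers of $\Lambda$. We put $\beta:=e^\Lambda$. The Euclidean and operator norms are $\|\cdot\|$, and the Frobenius norm is $\|\cdot\|_F$. For positive definite $X$ and $Y$ we write
\[
X\approx_\eps Y\iff e^{-\eps}Y\preceq X\preceq e^{\eps}Y,\qquad
\delta(X,Y):=\bigl\|\log(Y^{-1/2}XY^{-1/2})\bigr\|_F .
\]
For absolute constants $C_\eps$ and $C_K$ chosen in Section~\ref{sec:slow}, and a number $N$ of training windows, set
\begin{equation}\label{eq:params}
K:=\bigl\lceil C_K(p+r^2\Lambda^2)\bigr\rceil,\qquad
\eps_\ell:=C_\eps\sqrt{\ell(p+r\Lambda)/N}.
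\end{equation}

\subsection{Window predictor and square-root error scaling}

Stack $\ell$ consecutive outputs into a \emph{window} $Y_u^\ell:=(y_u,\dots,y_{u+\ell-1})\in\R^{p\ell}$. The regularized sample covariance of the first $N$ windows is
\begin{equation}\label{eq:sample}
\hSig_\ell:=\frac1N\Bigl(\beta^{-1}I+\sum_{u=1}^N Y_u^\ell (Y_u^\ell)^\top\Bigr).
\end{equation}

Any positive definite $pL\times pL$ matrix $\hM$ defines a forecast. Let $Q_s(\cdot\mid z_1,\dots,z_{s-1})$ be the law of the $s$th block of $\cN(0,\hM)$ given the earlier blocks. Inserting the $s-1$ most recent outputs gives $L$ Gaussian forecasts
\[
Q_{t,s}:=Q_s(\cdot\mid y_{t-s+1},\dots,y_{t-1})=\cN(\mu_{t,s},R_s),\qquad s=1,\dots,L.
\]
The \emph{window predictor} of $\hM$ is their normalized geometric mean:
\begin{equation}\label{eq:predictor}
\widehat P_t:=\cN(\widehat m_t,\widehat S_t),\qquad
\widehat S_t^{-1}:=\frac1L\sum_{s=1}^LR_s^{-1},\qquad
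\widehat m_t:=\widehat S_t\cdot\frac1L\sum_{s=1}^LR_s^{-1}\mu_{t,s}.
\end{equation}
With $\hM=\hSig_L$ this is an average of least-squares autoregressions. Balancing a truncation error of order $1/L$ against an estimation error of order $L/t$ gives our baseline.

\begin{theorem}[Square-root error scaling]\label{thm:slow}
Assume A--C and $K^2\le t\le T$. Take $L=\lfloor\sqrt t\rfloor$ and $N=t-2L$. The window predictor of $\hSig_L$ satisfies
\[
\E\err_t=\cO\Bigl(\frac{p^2+pr\Lambda+r^3\Lambda^2}{\sqrt t}\Bigr).
\]
\end{theorem}

\subsection{Contribution}

To reach error $1/t$, the window length must be almost proportional to $t$. The sample covariance is then too noisy to use directly, so we use it only to correct an estimate built from shorter windows. Define
\[
\Clip_{\Sigma,\eps}(X):=\Sigma^{1/2}f_\eps\bigl(\Sigma^{-1/2}X\Sigma^{-1/2}\bigr)\Sigma^{1/2},\qquad
f_\eps(\lambda):=\min\{e^\eps,\max\{e^{-\eps},\lambda\}\}.
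\]
This map moves the eigenvalues of $X$ relative to $\Sigma$ into $[e^{-\eps},e^\eps]$.

\begin{algo}[Multiscale clipping]\label{alg:main}
If $t<K$, output $\cN(0,\beta^6I)$. Otherwise:
\begin{enumerate}
\item Let $L$ be the power of two with $KL\le t<2KL$, and let $N=L\lfloor t/L\rfloor-2L$.
\item Set $\hM_1=\hSig_1$. For $\ell=1,2,4,\dots,L/2$, set
\[
\hM_{2\ell}=\Clip_{\hSig_{2\ell},\,\eps_{2\ell}}\bigl(\hM_\ell\oplus\hM_\ell\bigr).
\]
\item Output the window predictor \eqref{eq:predictor} of $\hM_L$.
\end{enumerate}
\end{algo}

\begin{theorem}[Optimal error scaling, informal version of Theorem~\ref{thm:main}]\label{thm:informal}
Under A--C, Algorithm~\ref{alg:main} runs in time $\cO(p^3T^3)$ and satisfies
\[
\E\err_t=\widetilde\cO\Bigl(\frac{(p+r^2)(p+r^3)}{t}\Bigr)\quad(K\le t\le T),\qquad
\sum_{t=K}^T\E\err_t=\widetilde\cO\bigl(p^2+pr+r^3\bigr).
\]
The steps $t<K$ add $\widetilde\cO(p^2+pr^2)$ to the regret. After $\operatorname{poly}(r,p,\Lambda)$ steps, the same bounds hold for $\E\|S_t^{-1/2}(\widehat m_t-m_t)\|^2$.
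\end{theorem}

We know of no earlier polynomial-time algorithm with polylogarithmic regret uniformly over this class. For ARMA processes the guarantee contains no system-dependent constant at all.

\begin{corollary}[All non-explosive ARMA processes]\label{cor:arma}
Let $\sum_{j=0}^ra_jy_{t-j}=\sum_{j=0}^rb_je_{t-j}$ with $a_0=b_0=1$, independent $e_t\sim\cN(0,1)$ and zero initial conditions. Suppose that the polynomials $a(z)=\sum a_jz^j$ and $b(z)=\sum b_jz^j$ have no zeros in the open unit disc. Then Algorithm~\ref{alg:main}, with a value of $\Lambda$ depending only on $r$ and $T$, has $\sum_{t\le T}\E\err_t=\cO(r^6\log^4T)$.
\end{corollary}

Zeros on the unit circle, repeated zeros and near cancellations between $a$ and $b$ are all allowed. The dependence on $t$ cannot be improved beyond logarithmic factors.

\begin{theorem}[Lower bound, informal version of Theorem~\ref{thm:lower}]
For $t\ge r$, every algorithm has $\E\err_t=\Omega(pr/t)$ on some system satisfying A--C.
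\end{theorem}

\begin{remark}[Scope]
We do not claim that the powers of $r$ and $\Lambda$ are optimal. We do not treat adversarial control inputs. Running times count arithmetic operations, with a symmetric eigendecomposition charged at cubic cost.
\end{remark}

\subsection{Related work}

\paragraph{Learning the Kalman filter.}
Kozdoba et al.\ \cite{KMTM19} used exponential forgetting to justify short autoregressions. Tsiamis and Pappas \cite{TP23} and Ghai et al.\ \cite{GLS20} obtained polylogarithmic regret for marginally stable $A$. Qian and Zheng \cite{QZ25} reduced it to $\cO(\log^3T)$. For a fixed system with a strictly stable filter, that is one logarithm better than our bound. However, the constants in all these results blow up as $\rho\to1$. The closest result is \cite{RJR20}, which has no dependence on $1-\rho$ but needs the filter to be diagonalizable with real poles. These works compare with the steady-state filter. It is the Kalman filter of the innovations representation, which has the form \eqref{eq:model}.

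Spectral filtering was introduced by Hazan, Singh and Zhang \cite{HSZ17} for symmetric $A$ with adversarial inputs. Its extensions in \cite{HLS18,MH25} either pay for the total energy of the noise or restrict the eigenvalues to a neighborhood of the real axis. Recovering $A,B,C,D$ is a different problem, which requires quantitative observability and controllability \cite{OO19,SBR19,BLMY23}.

\paragraph{Sources of our techniques.}
Ding, Epperly, Lin and Zhang \cite{DELZ24} proved that ESPRIT estimates separated frequencies at the optimal rate under high noise; see \cite{FL26,HL26} for recent work on subspace methods. They consider neither process noise nor prediction. Section~\ref{sec:overview} relates our argument to theirs.

Lee \cite{Lee22} applied low-rank approximation to Hankel matrices of dyadically growing size, and learned the input--output map of a stable system with only logarithmic dependence on its memory. Our multiscale plan follows his. His setting has observed white inputs, which supply an unbiased estimate of the impulse response and a known Euclidean error metric. Here the innovations are hidden, and the metric is itself unknown and may be very ill-conditioned.

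Averaging forecasts over window lengths and applying the chain rule is known from prediction of hidden Markov models \cite{SKLV18,HJW24}. Hierarchical low-rank covariance models are common in numerical work \cite{AFG16}. Clipping is a multiplicative relative of singular value soft thresholding \cite{KLT11}. The Cayley--Hamilton theorem was used to control marginally stable dynamics in \cite{HLS18,SBR19,TP23,GLS20}. Bounding a random Toeplitz matrix through its symbol is classical \cite{Mec07}.

\subsection{Technical overview}\label{sec:overview}

In \cite{DELZ24}, the dominant eigenspace of a noisy Toeplitz matrix is accurate only to the central limit scale, yet the shift operator computed from it is much more accurate. There are two reasons. The error inside the signal subspace is removed by a non-unitary change of basis. The error outside it has Toeplitz structure, so a one-step shift reduces it by the square root of the matrix size. We seek a similar gain from a one-step shift, and our normalization of the state resembles their change of basis, although none of the lemmas of \cite{DELZ24} applies directly.

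\subsubsection{Absorbing the error inside the signal subspace}

Iterating \eqref{eq:model} gives
\begin{equation}\label{eq:window}
Y_u^\ell=\Phi_\ell x_u+\Psi_\ell W_u^\ell,\qquad W_u^\ell:=(w_u,\dots,w_{u+\ell-1}).
\end{equation}
Here $\Phi_\ell$ has block rows $C,CA,\dots,CA^{\ell-1}$ and plays the role of the Vandermonde matrix. The matrix $\Psi_\ell$ is block lower triangular Toeplitz. Let $\Gamma_\ell:=\Psi_\ell\Psi_\ell^\top$, which is the covariance of $(y_1,\dots,y_\ell)$.

The process need not mix, so $\hSig_\ell$ need not be close to its expectation. The obstruction lies in the range of $\Phi_\ell$. We absorb it by normalizing the state with its own empirical Gram matrix. That is, we compare $\hSig_\ell$ with the random target
\begin{equation}\label{eq:target}
M_\ell:=\Gamma_\ell+\frac1N\Phi_\ell V_N\Phi_\ell^\top,\qquad V_N:=\beta^{-5}I+\sum_{u=1}^Nx_ux_u^\top .
\end{equation}
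What remains is a martingale term and a nearly Toeplitz noise term, and we obtain $\hSig_\ell\approx_{\eps_\ell}M_\ell$ (Lemma~\ref{lem:sample}).

\subsubsection{From operator norm to Frobenius norm}

The last estimate gives only $\delta(\hSig_L,M_L)\le\eps_L\sqrt{pL}$. But the two halves of a window interact only through the state at their common boundary, so $M_{2\ell}-M_\ell\oplus M_\ell$ has rank at most $2r$. Clipping repairs a low-rank discrepancy of any size at cost $\cO(\eps_{2\ell}\sqrt r)$. It amplifies the inherited error by only $e^{2\eps_{2\ell}}$, and these factors have a bounded product. The result is $\delta(\hM_L,M_L)=\cO(\eps_L(\sqrt p+\sqrt r\log L))$ (Theorem~\ref{thm:strong}).

\subsubsection{The gain from a one-step shift}

The divergence between the law of a window and $\cN(0,\hM_L)$ is a sum of $L$ one-step divergences. By time invariance, each of them can be moved to the current time. The window predictor therefore pays only a $1/L$ fraction of the total (Lemma~\ref{lem:shift}). This leaves one requirement: recent states must not be much larger than the training states in any direction. We deduce this from an approximate Cayley--Hamilton identity with small coefficients (Lemma~\ref{lem:CH}).

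\subsection{Organization}

Section~\ref{sec:slow} sets up the general error bound and proves Theorem~\ref{thm:slow}. Section~\ref{sec:main} proves the main theorem, assuming the results of Sections~\ref{sec:clip} and~\ref{sec:state} on clipping and on the state sequence. Appendix~\ref{app:prelim} lists standard facts, Appendix~\ref{app:conc} contains the concentration estimates, and Appendix~\ref{app:lower} proves the lower bound.

\section{Proof of the square-root error scaling}\label{sec:slow}

Call a pair of positive integers $(L,N)$ \emph{admissible} if $N\ge KL/2$ and $N+2L\le T$. We choose the constants in this order: first an exponent $a$, fixed in Lemma~\ref{lem:general}, then $C_\eps$, then $C_K$. In particular, $C_K$ is large enough that $K\ge4$ and $\eps_L\le1/2$ for every admissible pair.

An event holds \emph{with high probability} if it fails with probability $\cO(\beta^{-a})$. Since $\beta\ge2(r+p)$, we have $\mathbb P(\|w_u\|>\beta)\le e^{-\beta^2/8}$. Hence, with high probability,
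\begin{equation}\label{eq:crude}
\|x_u\|\le\kappa^2(1+2T\beta)\le\beta^3\qquad\text{for all }u\le2T.
\end{equation}
The next two lemmas are proved in Appendix~\ref{app:conc} and Section~\ref{sec:state}.

\begin{lemma}[Covariance comparison, weak estimate]\label{lem:sample}
With high probability, $\hSig_\ell\approx_{\eps_\ell}M_\ell$ for all admissible $(L,N)$ and all $\ell\le L$.
\end{lemma}

\begin{lemma}[State comparison]\label{lem:state}
With high probability, for all admissible $(L,N)$ and all $N<u\le N+3L$,
\[
x_u^\top V_N^{-1}x_u=\cO(r^2\Lambda^2/N).
\]
The implied constant does not depend on $C_K$.
\end{lemma}

Let $\cG$ be the event on which \eqref{eq:crude} and both conclusions hold. In the next two lemmas, $(L,N)$ is admissible, $t\le T$ satisfies $N+2L\le t<N+3L$, and $\hM$ is a positive definite matrix computed from $y_1,\dots,y_{N+L-1}$. The forecast is the window predictor of $\hM$. Put
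\[
\Delta:=\KL\bigl(\cN(0,\Gamma_L)\,\big\|\,\cN(0,\hM)\bigr).
\]

\begin{lemma}[From windows to one step]\label{lem:shift}
There are matrices $H_1,\dots,H_L\succeq0$, depending only on $\hM$ and the system, such that $\sum_sH_s=\Phi_L^\top\hM^{-1}\Phi_L$ and
\begin{equation}\label{eq:Z}
\E\err_t\le\E Z_t,\qquad Z_t:=\frac1L\Bigl(\Delta+\frac12\sum_{s=1}^Lx_{t-s+1}^\top H_sx_{t-s+1}\Bigr).
\end{equation}
Moreover,
\begin{equation}\label{eq:covKL}
\sum_{s=1}^L\KL\bigl(\cN(0,S_s)\,\|\,\cN(0,R_s)\bigr)\le\Delta .
\end{equation}
\end{lemma}

\begin{proof}
Fix $\hM$. For $x\in\R^r$, let $P^x=\cN(\Phi_Lx,\Gamma_L)$ be the law of a window started from the state $x$. Let $P^x_s$ be the conditional law of its $s$th block given the earlier ones. This law has covariance $S_s$. Define
\[
\varphi_s(x):=\E_{z\sim P^x}\KL\bigl(P_s^x(\cdot\mid z_{<s})\,\big\|\,Q_s(\cdot\mid z_{<s})\bigr).
\]
The divergence inside the expectation equals $\KL(\cN(0,S_s)\|\cN(0,R_s))+\frac12\|R_s^{-1/2}\nu\|^2$, where $\nu$ is the difference of the conditional means. The vector $\nu$ is linear in $x$ and in the centered vector $z-\Phi_Lx$. The cross term has mean zero, so
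\[
\varphi_s(x)=\varphi_s(0)+\tfrac12x^\top H_sx,\qquad H_s\succeq0,\qquad
\varphi_s(0)\ge\KL\bigl(\cN(0,S_s)\|\cN(0,R_s)\bigr).
\]
The chain rule gives
\[
\sum_s\varphi_s(x)=\KL\bigl(P^x\,\|\,\cN(0,\hM)\bigr)=\Delta+\tfrac12x^\top\Phi_L^\top\hM^{-1}\Phi_Lx .
\]
This identifies $\sum_sH_s$, shows that $\sum_s\varphi_s(0)=\Delta$, and proves \eqref{eq:covKL}.

By H\"older's inequality, a geometric mean of probability densities has integral at most one. Therefore
\begin{equation}\label{eq:holder}
\err_t\le\frac1L\sum_{s=1}^L\KL\bigl(\cN(m_t,S_t)\,\|\,Q_{t,s}\bigr).
\end{equation}
Fix $s$ and let $u=t-s+1$, so $u>N+L$. The $\sigma$-field $\mathcal F=\sigma(w_1,\dots,w_{u-1})$ determines $x_u$, $y_{<u}$ and $\hM$. By \eqref{eq:window}, given $\mathcal F$ the window $Y_u^L$ has law $P^{x_u}$. So the law of $y_t$ given $\mathcal F$ and $y_{<t}$ is $P_s^{x_u}(\cdot\mid y_u,\dots,y_{t-1})$. Averaging this law conditionally on $y_{<t}$ gives $\cN(m_t,S_t)$, while $Q_{t,s}$ is a function of $y_{<t}$. Convexity of $\KL$ in its first argument yields
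\[
\E\,\KL\bigl(\cN(m_t,S_t)\,\|\,Q_{t,s}\bigr)\le\E\,\varphi_s(x_{t-s+1}).
\]
Substituting into \eqref{eq:holder} proves \eqref{eq:Z}.
\end{proof}

For any $s\le t$, the same conditioning shows that $S_s$ is the covariance of $y_t$ given both $y_{<t}$ and $w_1,\dots,w_{t-s}$. Hence
\begin{equation}\label{eq:monotone}
S_s\preceq S_t\qquad(s\le t).
\end{equation}

\begin{lemma}[General error bound]\label{lem:general}
Suppose that $\hM\approx_{\eps_L}\hSig_L$ always holds. On $\cG$,
\begin{equation}\label{eq:general}
\Delta\le\delta(\hM,M_L)^2+\cO(r\Lambda),\qquad
\sum_sH_s\preceq eNV_N^{-1},\qquad
Z_t=\cO\Bigl(\frac{\delta(\hM,M_L)^2+r^3\Lambda^2}{L}\Bigr).
\end{equation}
If $a$ is a large enough absolute constant, then also
\begin{equation}\label{eq:bad}
\E\Bigl[\bigl(Z_t+\|S_t^{-1/2}(\widehat m_t-m_t)\|^2\bigr)\mathbf 1_{\cG^c}\Bigr]=\cO(1/T).
\end{equation}
\end{lemma}

\begin{proof}
On $\cG$ we have $\hM\approx_1M_L$. Write the eigenvalues of $\hM^{-1}M_L$ as $e^{\theta_i}$ with $|\theta_i|\le1$. Since $\Gamma_L\preceq M_L$,
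\[
2\Delta=\tr(\hM^{-1}\Gamma_L)-pL+\log\frac{\det\hM}{\det\Gamma_L}
\le\sum_i(e^{\theta_i}-1-\theta_i)+\log\frac{\det M_L}{\det\Gamma_L}.
\]
The sum is at most $\sum_i\theta_i^2=\delta(\hM,M_L)^2$. At most $r$ eigenvalues of $\Gamma_L^{-1}M_L$ differ from one, and each is at most $\beta^{\cO(1)}$ by B, C and \eqref{eq:crude}. This gives the first bound.

The inequality $M_L\succeq\Phi_LV_N\Phi_L^\top/N$ is equivalent to $\Phi_L^\top M_L^{-1}\Phi_L\preceq NV_N^{-1}$. This gives the second bound.

By Lemma~\ref{lem:state}, every state in \eqref{eq:Z} satisfies $x_ux_u^\top\preceq\cO(r^2\Lambda^2/N)V_N$. Hence
\[
\sum_sx_{t-s+1}^\top H_sx_{t-s+1}\le\cO(r^2\Lambda^2/N)\,\tr\Bigl(V_N\sum_sH_s\Bigr)=\cO(r^3\Lambda^2),
\]
which gives the third bound.

For \eqref{eq:bad}, note that we always have
\[
\tfrac12\beta^{-2}I\preceq\hM\preceq2\Bigl(1+\sum_{u\le T}\|y_u\|^2\Bigr)I .
\]
The matrices $R_s$ and $\widehat S_t$ obey the same bounds, and $S_t\succeq\kappa^{-1}I$. So $Z_t$ and $\|S_t^{-1/2}\widehat m_t\|^2$ are at most $\beta^c(1+\max_{u\le T}\|w_u\|)^c$, where $c$ does not depend on $a$, $C_\eps$ or $C_K$. Also $\E\|m_t\|^4\le\E\|y_t\|^4$. Thus the random variable multiplying $\mathbf 1_{\cG^c}$ has second moment at most $\beta^{c'}$, with $c'$ again independent of these constants. Take $a=c'+2$ and apply the Cauchy--Schwarz inequality.
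\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:slow}]
Since $t\ge KL$ and $K\ge4$, we have $N\ge t/2\ge KL/2$, so $(L,N)$ is admissible. On $\cG$, Lemma~\ref{lem:sample} gives $\delta(\hSig_L,M_L)^2\le pL\eps_L^2=\cO(p(p+r\Lambda))$. Apply Lemmas~\ref{lem:shift} and~\ref{lem:general}.
\end{proof}

The loss in this argument is the factor $pL$, which charges the operator norm error to every direction. The next section uses an estimate without this loss.

\section{Proof of the optimal error scaling}\label{sec:main}

\begin{theorem}[Optimal error scaling, formal version of Theorem~\ref{thm:informal}]\label{thm:main}
Assume A--C. Algorithm~\ref{alg:main} computes all forecasts up to time $T$ in $\cO(p^3T^3)$ operations, and the following hold.
\begin{enumerate}[label=(\alph*)]
\item For $t<K$, $\E\err_t=\cO(p\Lambda)$. For $K\le t\le T$,
\[
\E\err_t=\cO\Bigl(\frac{(p+r^2\Lambda^2)(p+r^3\Lambda^2)}{t}\Bigr).
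\]
\item The cumulative error satisfies
\[
\sum_{t=K}^T\E\err_t=\cO\bigl((p^2+pr\Lambda^2+r^3\Lambda^3)\log T\bigr).
\]
\item There is $t_1=\cO(K(p+r\Lambda^2))$, with $t_1\ge K$, such that for $t_1\le t\le T$,
\[
\E\|S_t^{-1/2}(\widehat m_t-m_t)\|^2\le8\,\E\err_t+\cO(1/T).
\]
Consequently,
\[
\E\sum_{t=t_1}^T\bigl(\|y_t-\widehat m_t\|^2-\|y_t-m_t\|^2\bigr)
=\cO\bigl(\|S_T\|\,(p^2+pr\Lambda^2+r^3\Lambda^3)\log T\bigr).
\]
\end{enumerate}
\end{theorem}

\begin{proof}
For each power of two $L$, the times $KL\le t<2KL$ split into $K$ \emph{stretches} $[N+2L,N+3L)$, on each of which $(L,N)$ is constant. Every pair used up to time $T$ is admissible and has $N+3L\le2KL$. The matrix $\hM_L$ depends only on $y_1,\dots,y_{N+L-1}$, and $\hM_L\approx_{\eps_L}\hSig_L$ by construction. So Lemmas~\ref{lem:shift} and~\ref{lem:general} apply. By Theorem~\ref{thm:strong} below, on $\cG$,
\begin{equation}\label{eq:strongused}
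\delta(\hM_L,M_L)^2=\cO\bigl(\eps_L^2(p+r\Lambda^2)\bigr),\qquad
\eps_L^2=\cO\Bigl(\frac{p+r\Lambda}{K}\Bigr)=\cO(1).
\end{equation}

\paragraph{Error at one time.}
For $t\ge K$, combine \eqref{eq:Z}, \eqref{eq:general}, \eqref{eq:bad} and \eqref{eq:strongused} with $L>t/(2K)$. For $t<K$, we have $\E\|y_t\|^2\le2pT\kappa^6\le\beta^6$ and $S_t\succeq\kappa^{-1}I$. Hence $2\E\err_t\le1+p\log(\kappa\beta^6)$. This proves (a).

\paragraph{Cumulative error.}
By \eqref{eq:Z} and \eqref{eq:bad}, it is enough to bound $\sum_tZ_t$ on $\cG$. Within a stretch, $\Delta$ and the $H_s$ do not change. Grouping the terms of \eqref{eq:Z} by $u=t-s+1$ and using \eqref{eq:general} gives
\begin{equation}\label{eq:stretch}
\sum_{t\in\text{stretch}}Z_t\le\Delta+\frac{eN}{2L}\,\tau\le\Delta+eK\tau,\qquad
\tau:=\sum_{u=N+1}^{N+3L}x_u^\top V_N^{-1}x_u .
\end{equation}
Lemma~\ref{lem:state} gives $\tau=\cO(r^2\Lambda^2/K)$, so $\tau\le1$ if $C_K$ is large. Since $\det(I+X)\ge1+\tr X$ for $X\succeq0$,
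\[
\tau\le2\log(1+\tau)\le2\bigl(\log\det V_{N+3L}-\log\det V_N\bigr).
\]
The range $(N,N+3L]$ lies in $(KL/2,2KL]$. An index $u$ therefore belongs to such ranges for at most two values of $L$, and to at most three ranges for each. Telescoping and \eqref{eq:crude} show that the sum of $\tau$ over all stretches is at most $12\log\det(\beta^5V_{2T})=\cO(r\Lambda)$.

There are at most $K\log_2T$ stretches. On each of them, \eqref{eq:general} and \eqref{eq:strongused} give
\[
K\Delta=\cO\bigl((p+r\Lambda)(p+r\Lambda^2)+Kr\Lambda\bigr)=\cO(p^2+pr\Lambda^2+r^3\Lambda^3).
\]
Summing \eqref{eq:stretch} proves (b).

\paragraph{Square loss.}
If $R_s\not\preceq2S_s$, then $R_s^{-1}S_s$ has an eigenvalue below $1/2$. The $s$th term of \eqref{eq:covKL} is then at least $\frac12(\log2-\frac12)>0.09$. On $\cG$ we have $\Delta=\cO(p+r\Lambda^2)$. So for $t\ge t_1$, with a suitable constant in $t_1$, at least half of the indices $s\le L$ satisfy $R_s\preceq2S_s\preceq2S_t$. Here we used \eqref{eq:monotone}. It follows that $\widehat S_t^{-1}\succeq S_t^{-1}/4$, and therefore
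\[
\err_t\ge\tfrac12\|\widehat S_t^{-1/2}(\widehat m_t-m_t)\|^2\ge\tfrac18\|S_t^{-1/2}(\widehat m_t-m_t)\|^2\qquad\text{on }\cG .
\]
With \eqref{eq:bad}, this proves the first claim in (c). The second follows from (b), \eqref{eq:monotone} and the identity
\[
\E\|y_t-\widehat m_t\|^2-\E\|y_t-m_t\|^2=\E\|\widehat m_t-m_t\|^2 .
\]

\paragraph{Running time.}
For one stretch, the sample covariances cost $\cO(Np^2L^2)$ operations. The clipping steps cost $\cO(p^3L^3)$, as does the block Cholesky factorization that yields all the $Q_s$. Each forecast then costs $\cO(p^3L^2)$. The total for one value of $L$ is $\cO(p^3(KL)^3)$, and these totals sum to $\cO(p^3T^3)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:arma}]
Use the observer canonical form with $x_1=0$. The matrix $A$ is a companion matrix of spectral radius at most one, the noise $e_t$ enters the state through $(b_j-a_j)_{j=1}^r$, and $y_t$ is the first state coordinate plus $e_t$. Each of $a$ and $b$ is a product of $r$ factors $1-\alpha z$ with $|\alpha|\le1$, so its coefficients have $\ell_1$ norm at most $2^r$. By \eqref{eq:schur}, $\|A^j\|\le(1+j(1+\|A\|))^{r-1}$, but a better bound is available here. The entries of $A^j$ are Taylor coefficients of $\operatorname{adj}(I-zA)/a(z)$. Each entry of this adjugate has coefficients of $\ell_1$ norm at most $2^r$, and the first $j+1$ coefficients of $1/a$ have $\ell_1$ norm at most $(j+1)^r$. Hence $\|A^j\|\le r2^r(j+1)^r$.

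The map $(y_1,\dots,y_T)\mapsto(e_1,\dots,e_T)$ is the triangular Toeplitz matrix of $a/b$. By the same reasoning its norm is at most $(2T)^r$, so $\Gamma_T\succeq(2T)^{-2r}I$. Thus A--C hold with $\Lambda=\cO(r\log T)$. Apply parts (a) and (b) with $p=1$.
\end{proof}

\section{Perturbation theory for eigenvalue clipping}\label{sec:clip}

The goal of this section is the following improvement of Lemma~\ref{lem:sample}.

\begin{theorem}[Covariance comparison, strong estimate]\label{thm:strong}
Let $(L,N)$ be admissible, with $L$ a power of two. On $\cG$, the matrix $\hM_L$ of Algorithm~\ref{alg:main} satisfies
\[
\delta(\hM_L,M_L)=\cO\bigl(\eps_L(\sqrt p+\sqrt r\log_2L)\bigr).
\]
\end{theorem}

The proof rests on two deterministic lemmas. Neither involves a condition number or a spectral gap.

\begin{lemma}[Boundary term]\label{lem:rank}
The matrix $M_{2\ell}-M_\ell\oplus M_\ell$ has rank at most $2r$.
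\end{lemma}

\begin{proof}
Regard $V_N$ as fixed, and run an auxiliary copy of \eqref{eq:model} from an independent initial state with law $\cN(0,V_N/N)$. For every $j$, its first $j$ outputs have covariance $M_j$. The second half of its first $2\ell$ outputs is $\Phi_\ell x_{\ell+1}+\Psi_\ell W_{\ell+1}^\ell$. The noise $W_{\ell+1}^\ell$ is independent of $x_{\ell+1}$ and of the first half. Hence, for some matrices $F$ and $F'$,
\[
M_{2\ell}-M_\ell\oplus M_\ell=
\begin{pmatrix}0&F\Phi_\ell^\top\\ \Phi_\ell F^\top&\Phi_\ell F'\Phi_\ell^\top\end{pmatrix}.
\]
Each block row has rank at most $r$.
\end{proof}

\begin{lemma}[Clipping]\label{lem:clip}
Let $\Sigma,M,M',X$ be positive definite. Suppose that $M\approx_\eps\Sigma$ and that $M-M'$ has rank at most $k$. Then
\[
\delta\bigl(\Clip_{\Sigma,\eps}(X),M\bigr)\le e^{2\eps}\,\delta(X,M')+2\eps\sqrt{2k}.
\]
\end{lemma}

\begin{proof}
Conjugating all four matrices by $\Sigma^{-1/2}$ preserves $\delta$ and ranks. So we may assume that $\Sigma=I$ and that clipping is the matrix function $f=f_\eps$. Let $\mathcal I=[e^{-\eps},e^\eps]$. By the triangle inequality, it suffices to bound $\delta(f(M'),M)$ and $\delta(f(X),f(M'))$.

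\paragraph{Step 1: The low-rank discrepancy.}
Suppose that $M'-M$ has $k_+$ positive and $k_-$ negative eigenvalues. The spectrum of $M$ lies in $\mathcal I$. By Weyl's inequalities, $M'$ has at most $k_+$ eigenvalues above $\mathcal I$ and at most $k_-$ below it. So $f(M')-M'$ has rank at most $k$, and $f(M')-M$ has rank at most $2k$. Thus at most $2k$ eigenvalues of $M^{-1/2}f(M')M^{-1/2}$ differ from one. Since $f(M')\approx_{2\eps}M$,
\[
\delta(f(M'),M)\le2\eps\sqrt{2k}.
\]

\paragraph{Step 2: The inherited error.}
Every matrix on the segment from $f(X)$ to $f(M')$ is at least $e^{-\eps}I$. Bounding $\delta$ by the length of this segment (Fact~\ref{fact:metric}) gives the first inequality in
\begin{align*}
\delta(f(X),f(M'))&\le e^{\eps}\|f(X)-f(M')\|_F
\le e^{2\eps}\|\log f(X)-\log f(M')\|_F\\
&\le e^{2\eps}\|\log X-\log M'\|_F
\le e^{2\eps}\delta(X,M').
\end{align*}
The second inequality is Fact~\ref{fact:lip} for the exponential on $[-\eps,\eps]$. The third is Fact~\ref{fact:lip} for the nearest-point map from $\R$ onto $[-\eps,\eps]$. The last is \eqref{eq:emi}.
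\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:strong}]
Put $d_\ell=\delta(\hM_\ell,M_\ell)/\sqrt\ell$. Lemma~\ref{lem:sample} gives $d_1\le\eps_1\sqrt p$. Apply Lemma~\ref{lem:clip} with
\[
\Sigma=\hSig_{2\ell},\qquad M=M_{2\ell},\qquad M'=M_\ell\oplus M_\ell,\qquad X=\hM_\ell\oplus\hM_\ell,\qquad k=2r .
\]
Its hypotheses hold by Lemmas~\ref{lem:sample} and~\ref{lem:rank}. Since $\delta(X,M')=\sqrt2\,\delta(\hM_\ell,M_\ell)$ and $\eps_{2\ell}=\eps_1\sqrt{2\ell}$, we obtain
\[
d_{2\ell}\le e^{2\eps_{2\ell}}d_\ell+4\eps_1\sqrt r .
\]
Over dyadic $\ell\le L$, the $\eps_\ell$ form a geometric progression with sum at most $4\eps_L\le2$. Hence $d_L\le e^4\eps_1(\sqrt p+4\sqrt r\log_2L)$. Multiplying by $\sqrt L$ completes the proof.
\end{proof}

\section{Comparison of recent and past states}\label{sec:state}

This section proves Lemma~\ref{lem:state}. We write a recent state as a combination of training states plus noise. The characteristic polynomial of $A$ gives such a combination, but its coefficients can be exponentially large in $r$. We first construct an approximate identity that has small coefficients and a prescribed delay $g$.

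\begin{lemma}[Approximate Cayley--Hamilton identity with a delay]\label{lem:CH}
Let $J=\lceil22r\Lambda\rceil$, and let $g\ge1$ be an integer with $Jg\le T$. There are an integer $m$ with $g\le m\le2Jg$ and real numbers $b_0,\dots,b_{m-g}$ such that
\[
\sum_jb_j^2\le\frac1g,\qquad\Bigl\|A^m-\sum_{j=0}^{m-g}b_jA^j\Bigr\|\le\beta^{-6}.
\]
\end{lemma}

\begin{proof}
The powers of $A$ span a space of dimension at most $r$. Give it the Frobenius inner product, and let $v_j$ be the coordinate vector of $A^j$ in an orthonormal basis. Put
\[
U_k=\beta^{-12}I+\sum_{0\le j<k}v_jv_j^\top .
\]
Since $\|v_j\|^2\le r\kappa^2$,
\[
\log\frac{\det U_{2Jg}}{\det U_0}\le r\log(1+\beta^{14})\le15r\Lambda\le J\log2 .
\]
So some $k\in\{0,2g,\dots,2g(J-1)\}$ satisfies $\det U_{k+2g}\le2\det U_k$. The inequality $\det(I+X)\ge1+\tr X$ for $X\succeq0$ then gives $\sum_{j=k}^{k+2g-1}v_j^\top U_k^{-1}v_j\le1$. Hence some $m\in[k+g,k+2g)$ has $v_m^\top U_k^{-1}v_m\le1/g$.

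Let $z=U_k^{-1}v_m$. Set $b_j=v_j^\top z$ for $j<k$, and $b_j=0$ otherwise. Then
\[
v_m=\sum_jb_jv_j+\beta^{-12}z,\qquad
\sum_jb_j^2+\beta^{-12}\|z\|^2=z^\top U_kz\le1/g .
\]
Both claims follow.
\end{proof}

Let $G_m:=\sum_{i<m}A^iBB^\top(A^i)^\top$ be the covariance that the noise adds to the state in $m$ steps. The next lemma is proved in Appendix~\ref{app:conc}.

\begin{lemma}[Excitation]\label{lem:excite}
There is an absolute constant $c_0\in(0,1/2]$ such that, with high probability, $V_N\succeq NG_m/4$ for all $N\le T$ and $1\le m\le c_0N/(r\Lambda)$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:state}]
Fix an admissible pair and take
\[
g=\Bigl\lfloor\frac{c_0N}{46r^2\Lambda^2}\Bigr\rfloor .
\]
If $C_K$ is large, then $g\ge3L$. Since $J\le23r\Lambda$, we have $2Jg\le c_0N/(r\Lambda)$. Let $m$ and $b$ be given by Lemma~\ref{lem:CH}. They are deterministic, and $m\le c_0N/(r\Lambda)\le N/2$.

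Let $N<u\le N+3L$ and put $n=u-m\ge1$. For $j\le m$, write $x_{n+j}=A^jx_n+\xi_j$. The $\xi_j$ are jointly Gaussian and centered, and $\xi_j$ has covariance $G_j\preceq G_m$. Then
\begin{equation}\label{eq:three}
x_u=\sum_{j=0}^{m-g}b_jx_{n+j}+\zeta+\Bigl(A^m-\sum_jb_jA^j\Bigr)x_n,\qquad
\zeta:=\xi_m-\sum_jb_j\xi_j .
\end{equation}
We bound the three terms in the norm $\|z\|_*:=(z^\top V_N^{-1}z)^{1/2}$. Recall that $\|z\|_*^2\le\theta$ is equivalent to $zz^\top\preceq\theta V_N$.

In the first term, the indices are distinct and satisfy $n+j\le u-g\le N$. By the Cauchy--Schwarz inequality, its squared norm is at most $\sum_jb_j^2\le1/g=\cO(r^2\Lambda^2/N)$.

For the second term, $(\sum_j|b_j|)^2\le m/g\le2J$. Applying the triangle inequality in $L^2$ to each linear functional gives
\[
\operatorname{Cov}(\zeta)\preceq\Bigl(1+\sum_j|b_j|\Bigr)^2G_m\preceq\cO(r\Lambda)\,G_m .
\]
As $\zeta$ is a centered Gaussian vector in $\R^r$, we have $\zeta\zeta^\top\preceq\cO(r+\Lambda)\operatorname{Cov}(\zeta)$ with high probability, simultaneously for all $N$ and $u$. Lemma~\ref{lem:excite} now gives $\|\zeta\|_*^2=\cO(r^2\Lambda^2/N)$.

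By \eqref{eq:crude} and $V_N\succeq\beta^{-5}I$, the third term has squared norm at most $\beta^5\beta^{-12}\beta^6\le1/N$. Adding the three bounds in \eqref{eq:three} proves the lemma.
\end{proof}

\appendix

\section{Preliminaries}\label{app:prelim}

\begin{fact}[Geometry of positive definite matrices {\cite[Section 6.1]{Bha07}}]\label{fact:metric}
The function $\delta$ is a metric, invariant under $X\mapsto FXF^\top$ for invertible $F$. It is the minimum of $\int\|\gamma^{-1/2}\gamma'\gamma^{-1/2}\|_F$ over paths $\gamma$ of positive definite matrices with the given endpoints. Moreover,
\begin{equation}\label{eq:emi}
\|\log X-\log Y\|_F\le\delta(X,Y).
\end{equation}
\end{fact}

\begin{fact}[Lipschitz matrix functions]\label{fact:lip}
Let $X$ and $Y$ be symmetric, and let $h$ be $c$-Lipschitz on an interval containing both spectra. Then $\|h(X)-h(Y)\|_F\le c\|X-Y\|_F$.
\end{fact}

\begin{proof}
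Let $(\lambda_i,u_i)$ and $(\mu_j,v_j)$ be orthonormal systems of eigenpairs of $X$ and $Y$. Then $\|h(X)-h(Y)\|_F^2=\sum_{i,j}(h(\lambda_i)-h(\mu_j))^2(u_i^\top v_j)^2$. Compare with the same formula for the identity function.
\end{proof}

\begin{fact}[Hanson--Wright inequality \cite{RV13}]\label{fact:HW}
Let $\xi$ be a standard real Gaussian vector, $F$ a Hermitian matrix and $\theta>0$. With probability at least $1-2e^{-\theta}$,
\[
|\xi^\top F\xi-\tr F|=\cO\bigl(\|F\|_F\sqrt\theta+\|F\|\theta\bigr).
\]
\end{fact}

\begin{fact}[Self-normalized martingales {\cite[Theorem 1]{APS11}}]\label{fact:self}
Let $(\mathcal F_u)$ be a filtration. Let $x_u$ be $\mathcal F_{u-1}$-measurable, and let $\eta_u$ be $\mathcal F_u$-measurable and standard Gaussian given $\mathcal F_{u-1}$. Put $X_N=\sum_{u\le N}x_ux_u^\top$ and fix $\lambda,\theta>0$. With probability at least $1-e^{-\theta}$, for all $N$,
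\[
\Bigl\|(\lambda I+X_N)^{-1/2}\sum_{u\le N}\eta_ux_u\Bigr\|^2\le\log\det(I+X_N/\lambda)+2\theta .
\]
\end{fact}

\begin{fact}[Toeplitz symbols]\label{fact:symbol}
A finite block Toeplitz matrix with blocks $F_j$ has norm at most $\sup_\omega\|\sum_jF_je^{\mathrm ij\omega}\|$. If $F_j=0$ for $|j|>k$, where $k\ge1$, this supremum is at most twice the maximum over $8k$ equally spaced angles.
\end{fact}

The first claim follows from Parseval's identity. The second follows from Bernstein's inequality for trigonometric polynomials.

\section{Deferred proofs for Sections~\ref{sec:slow} and~\ref{sec:state}}\label{app:conc}

Lemmas~\ref{lem:sample} and~\ref{lem:excite} both follow from one estimate for the joint Gram matrix of states and noise windows. Write $X_N=\sum_{u\le N}x_ux_u^\top$.

\begin{lemma}[Joint Gram matrix]\label{lem:gram}
Let $U$ be a fixed $d\times(r+p)$ matrix with orthonormal rows. Put $e_u=Uw_u$ and $E_u^\ell=(e_u,\dots,e_{u+\ell-1})$. There is an absolute constant $C_0\ge1$ such that the following holds with high probability. For all $N\le T$ and $\ell\ge1$ with
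\[
\sigma:=C_0\sqrt{\ell(d+r\Lambda)/N}\le1,
\]
and for all $f\in\R^r$ and $h\in\R^{d\ell}$,
\[
\Bigl|\sum_{u=1}^N(f^\top x_u+h^\top E_u^\ell)^2-f^\top X_Nf-N\|h\|^2\Bigr|
\le\sigma\bigl(f^\top X_Nf+\beta^{-7}\|f\|^2+N\|h\|^2\bigr).
\]
\end{lemma}

\begin{proof}
After expanding the square, we must bound a noise term and a cross term. Union bounds over $N$, $\ell$, lags and angles involve $\beta^{\cO(1)}$ events, so they add only $\cO(\Lambda)$ to the tail parameter $\theta$.

\paragraph{Step 1: The noise term.}
Let $n=N+\ell-1$. Since $\sigma\le1$, we have $2\ell-1\le n\le2N$. In this step, read the indices of $e_1,\dots,e_n$ modulo $n$, which adds $\ell-1$ windows that wrap around. The matrix $\sum_{u=1}^nE_u^\ell(E_u^\ell)^\top-nI$ is then block Toeplitz, with Hermitian symbol
\[
F(\omega)=\sum_{|j|<\ell}e^{\mathrm ij\omega}\sum_{u=1}^ne_ue_{u+j}^\top-nI_d .
\]
Fix $\omega$ and a unit vector $z\in\mathbb C^d$. Then $z^*F(\omega)z+n$ is a quadratic form in the standard Gaussian vector $(e_1,\dots,e_n)$. Its matrix is the Kronecker product of a circulant having $2\ell-1$ unimodular diagonals with the rank-one projector $\bar zz^\top$. This matrix has trace $n$, norm at most $2\ell$, and squared Frobenius norm at most $2\ell n$.

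Apply Fact~\ref{fact:HW} with $\theta=\cO(d+\Lambda)$. Take a union bound over a $1/4$-net of at most $9^{2d}$ vectors $z$ and over the angles in Fact~\ref{fact:symbol}. Since $\ell(d+\Lambda)\le N$, we get
\[
\sup_\omega\|F(\omega)\|=\cO\bigl(\sqrt{\ell N(d+\Lambda)}\bigr).
\]

The added windows are the columns of a block Hankel matrix built from $2\ell-2$ distinct vectors $e_u$. Reversing its columns makes it block Toeplitz. At each angle its symbol is a Gaussian vector in $\mathbb C^d$ whose real and imaginary parts have covariance at most $2\ell I$. By Fact~\ref{fact:symbol}, its squared norm is $\cO(\ell(d+\Lambda))$ with high probability. Removing these windows and using $n-N<\ell$ gives
\begin{equation}\label{eq:noise}
\Bigl\|\sum_{u=1}^NE_u^\ell(E_u^\ell)^\top-NI\Bigr\|=\cO\bigl(\sqrt{\ell N(d+\Lambda)}\bigr).
\end{equation}

\paragraph{Step 2: The cross term.}
Put $V'=X_N+\beta^{-7}I$. Fix a lag $0\le j<T$ and a unit vector $z\in\R^d$. Apply Fact~\ref{fact:self} with $\eta_u=z^\top e_{u+j}$ and $\mathcal F_u=\sigma(w_1,\dots,w_{u+j})$. On the event \eqref{eq:crude}, the logarithmic determinant is $\cO(r\Lambda)$. A union bound over $j$ and over a $1/2$-net of at most $5^d$ vectors gives
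\[
\Bigl\|\sum_{u\le N}e_{u+j}x_u^\top(V')^{-1/2}\Bigr\|^2=\cO(d+r\Lambda).
\]
Stacking the lags $j<\ell$ multiplies this bound by at most $\ell$. Therefore
\[
2\Bigl|\sum_{u\le N}(f^\top x_u)(h^\top E_u^\ell)\Bigr|
\le\cO\Bigl(\sqrt{\ell(d+r\Lambda)/N}\Bigr)\bigl(f^\top V'f+N\|h\|^2\bigr).
\]
Together with \eqref{eq:noise}, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sample}]
Apply Lemma~\ref{lem:gram} with $U=I$. Choose $C_\eps$ so that $\sigma+2/N\le\eps_\ell/2$. For admissible pairs this also ensures $\sigma\le1$. Given $z\in\R^{p\ell}$, take $f=\Phi_\ell^\top z$ and $h=\Psi_\ell^\top z$. By \eqref{eq:sample}, \eqref{eq:window} and \eqref{eq:target},
\begin{align*}
Nz^\top\hSig_\ell z&=\beta^{-1}\|z\|^2+\sum_{u\le N}(f^\top x_u+h^\top W_u^\ell)^2,\\
Nz^\top M_\ell z&=f^\top X_Nf+\beta^{-5}\|f\|^2+N\|h\|^2 .
\end{align*}
Assumptions B and C give $\|f\|^2\le T\kappa^4\|z\|^2$ and $\|h\|^2\ge\kappa^{-1}\|z\|^2$. So each of $\beta^{-1}\|z\|^2$ and $\beta^{-5}\|f\|^2$ is at most $\|h\|^2\le z^\top M_\ell z$. Hence
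\[
|z^\top(\hSig_\ell-M_\ell)z|\le(\sigma+2/N)\,z^\top M_\ell z\le\tfrac12\eps_\ell\,z^\top M_\ell z .
\]
As $\eps_\ell\le1/2$, this implies $\hSig_\ell\approx_{\eps_\ell}M_\ell$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:excite}]
The claim is trivial if $B=0$. Otherwise, let the rows of $U$ be an orthonormal basis of the row space of $B$, so that $d\le r$ and $Bw_u=BU^\top e_u$. For $z\in\R^r$ we can write
\[
z^\top x_{u+m}=f^\top x_u+h^\top E_u^m,\qquad f=(A^m)^\top z,\qquad\|h\|^2=z^\top G_mz .
\]
Apply Lemma~\ref{lem:gram} with window length $m$ and with $N-m\ge N/2$ windows. If $c_0$ is small, then $\sigma\le1/2$, and so
\[
z^\top X_Nz\ge\sum_{u\le N-m}(z^\top x_{u+m})^2\ge\frac N4\,z^\top G_mz-\beta^{-7}\|f\|^2 .
\]
Since $\|f\|\le\beta\|z\|$, it follows that $V_N=X_N+\beta^{-5}I\succeq NG_m/4$.
\end{proof}

\section{Lower bound for prediction}\label{app:lower}

The following standard Bayesian argument shows that the scaling in Theorem~\ref{thm:main} is optimal in $t$, up to logarithms.

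\begin{theorem}[Lower bound]\label{thm:lower}
Let $\kappa\ge\sqrt{pr}$ and $r\le t\le T$. For every forecasting algorithm, each of the following holds for some system satisfying A--C:
\[
\E\err_t=\Omega(pr/t),\qquad
\E\|S_t^{-1/2}(\widehat m_t-m_t)\|^2=\Omega(pr/t),\qquad
\sum_{u=1}^T\E\err_u\ge\frac{pr}2\bigl(\log\lfloor T/r\rfloor-2\bigr).
\]
\end{theorem}

\begin{proof}
Let $A$ be the cyclic shift on $\R^r$ and let $x_1$ be the first basis vector. Take $B=0$ and $DD^\top=I$. The outputs then cycle through the columns of $C$, each observed in standard Gaussian noise, and $S_t=I$. Assumptions A--C hold whenever the entries of $C$ lie in $[-1,1]$.

The column needed at time $t$ has been observed $k=\lceil t/r\rceil-1$ times before. Draw the entries of $C$ independently and uniformly from $\{\pm\gamma\}$, where $\gamma^2=1/(k+1)\ge r/(2t)$. The Bayes forecast factorizes over the $p$ coordinates, so it suffices to treat one coordinate. The two possible laws of its $k$ observations are Gaussians with identity covariance and means at distance at most $2$. Their total variation distance is below $0.7$.

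The divergence $\KL$ dominates the squared Hellinger distance. So, for any law $Q$ on $\R$, the triangle inequality for the Hellinger distance gives
\[
\KL(\cN(\gamma,1)\|Q)+\KL(\cN(-\gamma,1)\|Q)\ge1-e^{-\gamma^2/2}\ge\gamma^2/4 .
\]
The Bayes risk per coordinate is therefore at least $\frac12\cdot0.3\cdot\gamma^2/4$. This proves the first bound. The second follows in the same way from $(\mu-\gamma)^2+(\mu+\gamma)^2\ge2\gamma^2$.

For the third, draw the entries of $C$ independently and uniformly from $[-1,1]$. The cumulative Bayes risk is the mutual information between $C$ and $(y_1,\dots,y_T)$. Each entry has differential entropy $\log2$. Its sample mean has variance at most $1/\lfloor T/r\rfloor$, so its conditional entropy is at most $\frac12\log(2\pi e/\lfloor T/r\rfloor)$. Summing over the $pr$ entries gives the claim.
\end{proof}

\end{document}
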